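\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx,array,placeins}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\KK}{\mathrm K}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
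\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{Barycentric Cuts in All Dimensions\\ and a Proof of Gr\"unbaum's Conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every convex body in $\R^n$, $n\ge2$, has an interior point which is the centroid of at least $n+1$ hyperplane sections, and of at least $n+2$ when $n$ is odd. This answers, in all dimensions, a question raised by Gr\"unbaum in 1961. The main step is a lower bound, obtained from K-theory, for the rank of an antipodal linking form in a family of odd functions on the sphere.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $n\ge2$, and let $K\subset\R^n$ be a \emph{convex body}, that is, a compact convex set that has interior points. For a hyperplane $H$ meeting $\inte K$, let
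\[
 c(K\cap H)=\frac1{\vol_{n-1}(K\cap H)}\int_{K\cap H}x\,d\vol_{n-1}(x)
\]
be the centroid of the corresponding section. We call $H$ \emph{barycentric at $p$} when this centroid is $p$, and we denote the set of all such unoriented hyperplanes by
\[
 \mathcal B_K(p):=\{H:\ c(K\cap H)=p\}.
\]
A hyperplane is \emph{halving} if it divides $K$ into two parts of equal volume.

The subject of this paper is the following question of Gr\"unbaum \cite{Gru61}, which we state as a conjecture, following \cite{JZ}; see also \cite[A8]{CFG} and \cite[Question~1]{PTW}.

\begin{conjecture}[Gr\"unbaum's conjecture]\label{conj:grunbaum}
Each convex body $K\subset\R^n$ has an interior point $p$ with $\#\mathcal B_K(p)\ge n+1$.
\end{conjecture}

Gr\"unbaum proposed two candidates for $p$, and both are now known to fail. The first is the centroid of $K$. It may lie on just one barycentric hyperplane, as shown by Myroshnychenko, Tatarko and Yaskin \cite{MTY} for $n\ge5$ and by Wang, Xiong and Yang \cite{WXY} for $n\ge3$. The second is the point of maximal halfspace depth, or Tukey median, for which Gr\"unbaum published an argument in \cite[\S6.2]{Gru63}. Pat\'akov\'a, Tancer and Wagner \cite{PTW} showed that one of its steps is false, which reopened the conjecture. They also proved that the Tukey median lies on at least four barycentric hyperplanes when $n\ge3$. Jiao and Zhu \cite{JZ} showed that four is optimal at this point in every dimension $n\ge3$. By moving the point they obtained five hyperplanes, and hence the conjecture for $n=4$.

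A different approach, due to Karasev \cite{Kar11} and to Blagojevi\'c and Karasev \cite{BK16}, bounds the multiplicity of an arbitrary continuous map $\mathbb{RP}^n\to\Sph^n$ by Stiefel--Whitney classes. The resulting bound depends on the binary expansion of $n$. It equals $n/2+1$ in the most favorable dimensions $n=2^j-2$, and only $2$ when $n=2^j-1$. Table~\ref{tab:history} collects these results.

\begin{table}[htbp]
\centering
\caption{Results related to Conjecture~\ref{conj:grunbaum}.}
\label{tab:history}
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\textwidth}{@{}p{0.13\textwidth}>{\raggedright\arraybackslash}Xp{0.2\textwidth}@{}}
\toprule
Year & Result & Reference\\
\midrule
1961 & The question is raised. & \cite{Gru61}\\
2011, 2016 & At least $n/2+1$ hyperplanes when $n=2^j-2$. & \cite{Kar11,BK16}\\
2022 & At least four hyperplanes for $n\ge3$. The conjecture holds for $n\le3$. & \cite{PTW}\\
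2025, 2026 & The centroid may lie on only one barycentric hyperplane. & \cite{MTY,WXY}\\
2026 & The Tukey median may lie on only four. Some point lies on five for $n\ge3$, so the conjecture holds for $n=4$. & \cite{JZ}\\
 & At least $2\lceil n/2\rceil+1$ hyperplanes for every $n\ge2$. & Theorem~\ref{intro:cuts}\\
 & The conjecture holds in every dimension. & Corollary~\ref{intro:conj}\\
\bottomrule
\end{tabularx}
\end{table}
\FloatBarrier

\medskip
\noindent\textbf{Main results.}
Our main theorem applies to every convex body. No smoothness, strict convexity or genericity is assumed.

\begin{maintheorem}[Theorem~\ref{thm:cuts}]\label{intro:cuts}
Let $K\subset\R^n$, $n\ge2$, be a convex body. Then either infinitely many halving hyperplanes are barycentric at one interior point, or
\[
 \#\mathcal B_K(p)\ge
 \begin{cases}n+1,& n\text{ even},\\ n+2,& n\text{ odd},\end{cases}
\]
for almost every $p$ in some nonempty open subset of $\inte K$.
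\end{maintheorem}

\begin{maincorollary}\label{intro:conj}
Conjecture~\ref{conj:grunbaum} is true for every $n\ge2$.
\end{maincorollary}

The hyperplanes in $\mathcal B_K(p)$ correspond to the antipodal pairs of critical points of an odd function on $\Sph^{n-1}$, the centered halfspace volume. We do not specify a point $p$ in advance. Instead we show that, for some $p$, this function has a superlevel set with large homology.

Call an odd $C^1$ function $f$ on $\Sph^{n-1}$ \emph{admissible} if the set
\[
 Z(f):=\{u\in\Sph^{n-1}:\ f(u)=0,\ \nabla f(u)=0\}
\]
is the disjoint union of a compact set and its antipodal image. This holds, for example, when $Z(f)$ is finite. A family $(f_p)_{p\in\R^n}$ of odd functions, continuous in the $C^1$ norm, is \emph{asymptotically linear} if the functions $f_p-\ip p\cdot$ are uniformly bounded in $C^1$.

\begin{maintheorem}[Theorem~\ref{thm:rank}]\label{intro:rank}
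Let $n\ge2$ be even, and let $(f_p)_{p\in\R^n}$ be an asymptotically linear family of admissible functions on $\Sph^{n-1}$. Then
\[
 \dim\widetilde H_{n/2-1}\bigl(\{f_p>0\};\C\bigr)\ge n
\]
for all $p$ in a nonempty open set.
\end{maintheorem}

The family $f_p=\ip p\cdot$ shows that admissibility cannot be dropped, even at a single point. Odd dimensions are reduced to Theorem~\ref{intro:rank} by a suspension.

We outline the proof of Theorem~\ref{intro:rank}. The homology group in the statement carries a Hermitian form, given by linking one cycle with the antipodal image of another. This is a version of the form of Browder and Livesay \cite{BL73}. In a family for which $0$ is always a regular value, these groups form a flat bundle. The difference of its positive and negative parts is a K-theory class, as in \cite{Ati69}. We show that, after multiplication by a power of $2$, this class extends to admissible families, in which the homology may jump. If the rank of the form stays below $n$, then the degree $n$ part of the Chern character is a polynomial in the lower parts, and this forces the class to vanish. On the other hand, a computation with the cubic $\sum_j\operatorname{Re}z_j^3$ detects the class at the prime $3$.

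Several ingredients have earlier models. We glue bundles of different ranks in the manner of Furuta's vectorial bundles; see \cite{Gomi}. Extending Chern classes across isotropic reductions is familiar from the Satake compactification \cite{CL,GP}. The averaged flat connection in Lemma~\ref{lem:connection} is of the kind used in \cite{BL95}. We prove the versions that we need.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:volume} establishes Morse inequalities for the halfspace volume of an arbitrary convex body. Section~\ref{sec:linking} introduces the linking form and describes how it varies in an admissible family. Section~\ref{sec:rank} constructs the K-theory class and proves Theorem~\ref{intro:rank}. Section~\ref{sec:cuts} treats odd dimensions and proves Theorem~\ref{intro:cuts}.

\section{The halfspace volume and its critical points}\label{sec:volume}

All homology groups are singular homology groups with complex coefficients, and $\widetilde b_i$ denotes the $i$th reduced Betti number. We write $\tau(u)=-u$ for the antipodal map. For a function $f$ on a sphere we put
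\[
 A^t(f):=\{f>t\},
\]
and we omit $f$ when it is clear from the context.

\subsection{The gradient formula}

Normalize $\vol(K)=1$. For $p\in\R^n$ and $u\in\Sph^{n-1}$, set
\[
 V_p(u):=\vol\bigl(K\cap\{x:\ip{x-p}u\le0\}\bigr)-\tfrac12 .
\]
This function is continuous in $(p,u)$ and odd in $u$. The hyperplane $p+u^\perp$ meets $\inte K$ exactly when $|V_p(u)|<\frac12$. The hyperplanes meeting $\inte K$ form an $n$-manifold, on which we consider the map $\Gamma(H):=c(K\cap H)\in\inte K$.

Formula \eqref{eq:gradient} below is known; see \cite{PTW}. We include its proof, since the same computation gives the regularity of $\Gamma$.

\begin{lemma}\label{lem:gradient}
The map $\Gamma$ is locally Lipschitz. The function $(p,u)\mapsto V_p(u)$ is $C^1$ on the set where $|V_p(u)|<\frac12$, and on this set its spherical gradient is
\begin{equation}\label{eq:gradient}
 \nabla V_p(u)=\vol_{n-1}(K\cap H)\,\bigl(p-c(K\cap H)\bigr),\qquad H=p+u^\perp .
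\end{equation}
In particular, for $p\in\inte K$ the elements of $\mathcal B_K(p)$ correspond bijectively to the antipodal pairs of critical points of $V_p$.
\end{lemma}

\begin{proof}
Fix a hyperplane meeting $\inte K$. Choose coordinates in which it is $\{x_n=0\}$ and in which $K$ lies between the balls of radii $2\rho$ and $R$ about the origin. Write nearby hyperplanes as $H(y,s)=\{x_n=\ip y{x'}+s\}$ with $|s|\le\rho$. Let $K(y,s)\subset\R^{n-1}$ be the projection of $K\cap H(y,s)$.

If $x'\in K(y,s)$ and $0<\theta\le1$, then by convexity $K$ contains the ball of radius $\theta\rho$ about the point of $H(y,s)$ above $(1-\theta)x'$. Hence
\[
 (1-\theta)K(y,s)\subset K(\tilde y,\tilde s)
 \qquad\text{whenever}\qquad R|y-\tilde y|+|s-\tilde s|\le\theta\rho .
\]
The same holds with the two sections exchanged, so their symmetric difference has volume $O(|y-\tilde y|+|s-\tilde s|)$. Therefore the volume $a(y,s)>0$ and the centroid $\kappa(y,s)$ of $K(y,s)$ are locally Lipschitz, and so is
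\begin{equation}\label{eq:Gamma}
 \Gamma(H(y,s))=\bigl(\kappa(y,s),\ \ip y{\kappa(y,s)}+s\bigr).
\end{equation}
By Fubini's theorem, the volume $v(y,s)$ of the part of $K$ below $H(y,s)$ has the continuous differential
\begin{equation}\label{eq:dv}
 dv=a\,\bigl(\ip\kappa{dy}+ds\bigr).
\end{equation}
If $p=(p',0)$ and $u$ is a positive multiple of $(w,1)$, then $V_p(u)=v(-w,\ip w{p'})-\frac12$. Differentiating at $w=0$ gives \eqref{eq:gradient}.
\end{proof}

\subsection{Morse inequalities at almost every point}

Although $V_p$ need not be $C^2$, the Lipschitz property of $\Gamma$ is enough to count its critical points.

\begin{lemma}\label{lem:morse}
For almost every $p\in\inte K$, the function $V_p$ has finitely many critical points, and for any two regular values $s<t$,
\[
 \#\{u:\ \nabla V_p(u)=0,\ s<V_p(u)<t\}\ \ge\ \sum_i\dim H_i\bigl(A^s(V_p),A^t(V_p)\bigr).
\]
\end{lemma}

\begin{proof}
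By Rademacher's theorem and the area formula \cite[Chapter~3]{EG}, for almost every $p$ the map $\Gamma$ has an invertible differential at every point of $\Gamma^{-1}(p)$. Fix such a $p$ and a critical point of $V_p$. Use the coordinates of the preceding proof with $p$ as origin, so that $\kappa(0,0)=0$. By \eqref{eq:Gamma}, the matrix $\partial_y\kappa(0,0)$ is invertible. Near the critical point, $V_p$ is represented up to a constant by $v(y,0)$, and \eqref{eq:dv} gives
\[
 \nabla_yv(y,0)=Ly+o(|y|)
\]
with $L$ invertible. The matrix $L$ is symmetric, because $y\mapsto Ly$ is the locally uniform limit of the gradient fields $\delta^{-1}(\nabla_yv)(\delta y,0)$. Thus
\[
 v(y,0)=v(0,0)+\tfrac12\ip{Ly}y+e(y),\qquad e=o(|y|^2),\quad\nabla e=o(|y|).
\]
In particular, the critical points are isolated, and so they are finite in number.

Multiply $e$ by a cutoff that vanishes for $|y|\le\delta$, equals $1$ for $|y|\ge2\delta$, and has gradient $O(1/\delta)$. For small $\delta$ this creates no new critical point. Do this at each critical point, and then smooth the result away from the critical points. We obtain a smooth Morse function $g$, arbitrarily $C^1$-close to $V_p$, with the same critical points and critical values. The gradient of $g$ is transverse to the level sets of $V_p$ near the levels $s$ and $t$. Its flow therefore gives a homotopy equivalence between the pairs $(A^s,A^t)$ of the two functions. Now apply the Morse inequalities \cite[\S5]{Milnor} to $-g$.
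\end{proof}

\section{The antipodal linking form}\label{sec:linking}

In this section and the next, $n=2l$ is even and $k=l-1$. A \emph{cycle} means a reduced singular $k$-cycle in $\Sph^{n-1}=\Sph^{2k+1}$.

\subsection{The linking rank}

Disjoint cycles have a linking number, and $\lk(z,w)=(-1)^l\lk(w,z)$. Let $f$ be an odd continuous function. Then $A^0(f)$ is disjoint from its antipodal image. Since $\tau$ preserves orientation,
\[
 [z,w]:=i^{\,l}\,\lk(z,\tau\overline w)
\]
is a Hermitian form on $\widetilde H_k(A^0(f))$. The symbol $\perp$ and the word \emph{isotropic} will always refer to this form.

\begin{definition}
The \emph{linking rank} $r(f)$ is the supremum of the ranks of the matrices $([z_i,z_j])$ over all finite collections of cycles $z_i$ in $A^0(f)$.
\end{definition}

Cycles have compact support. Hence, if $r(f)\ge n$, then $\widetilde b_k(A^t(f))\ge n$ for all small $t\ge0$, and $r(g)\ge n$ for every odd $g$ uniformly close to $f$.

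Now let $f$ be smooth and let $t\ge0$ be a regular value. The complement of $A^{-t}$ is a compact manifold with boundary whose interior is $\tau A^t$. By Alexander duality, a cycle $z$ in $A^{-t}$ satisfies
\begin{equation}\label{eq:duality}
 z\text{ bounds in }A^{-t}
 \iff
 \lk(z,\tau w)=0\text{ for every cycle }w\text{ in }A^t .
\end{equation}
We denote by $M(f,t)$ the quotient of $\widetilde H_k(A^t)$ by the radical of $[\cdot,\cdot]$. It is a finite-dimensional space with a nondegenerate Hermitian form.

\subsection{Charts and isotropic subspaces}

Let $B$ be a compact connected smooth manifold, possibly with boundary, and let $E\to B$ be an oriented Euclidean bundle of rank $n$. A \emph{family over $B$} is a continuous function $f$ on the sphere bundle $S(E)$ whose restrictions $f_b$ to the fibers are odd and $C^1$, with continuous fiberwise gradient. It is \emph{admissible} if every $f_b$ is. Admissibility is an open condition in the fiberwise $C^1$ norm.

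Suppose that $f$ is smooth, and fix $T>0$. An \emph{arc} is a maximal trajectory of some $\nabla f_b$ inside $\{|f_b|<T\}$. The map $\tau$ sends arcs to arcs, reversing their direction.

\begin{definition}
A \emph{chart} is a triple $(U,t,N)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $U\subset B$ is open, and $t\in(T/2,T)$ is a regular value of $f_b$ for all $b\in U$.
\item $N$ is an open subset of $S(E)|_U$ which is a union of arcs, and $N\cap\tau N=\varnothing$.
\item For $b\in U$, every critical point of $f_b$ in $\{|f_b|<T\}$ lies in $N\cup\tau N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:charts}
Let $f^0$ be an admissible family over $B$. If $T$ is small enough and $f$ is a smooth family sufficiently close to $f^0$ in the fiberwise $C^1$ norm, then $B$ is covered by charts $(U_\alpha,t_\alpha,N_\alpha)$ for $f$, where $1\le\alpha\le m$ and
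\[
 t_1>t_2>\dots>t_m .
\]
\end{lemma}

\begin{proof}
Trivialize $E$ isometrically near $b_0\in B$. By admissibility, $Z(f^0_{b_0})\subset O\cup\tau O$ for an open set $O$ whose distance from $\tau O$ is at least some $\rho>0$. By compactness there is $\delta>0$ with the following property. For $b$ near $b_0$ and $f$ near $f^0$, at each point outside $O\cup\tau O$ we have $|f_b|\ge\delta$ or $|\nabla f_b|\ge\delta$.

Let $T<\min(\delta,\delta\rho/2)$. Along an arc meeting both $O$ and $\tau O$, the function $f_b$ would change by at least $\delta\rho>2T$. So there is no such arc, and the union $N$ of the arcs meeting $O$ satisfies (ii) and (iii). Finitely many of these neighborhoods cover $B$, so one $T$ works for all of them. Sard's theorem then provides a regular level in $(T/2,T)$ near each point of $B$. After shrinking the neighborhoods, we may perturb the levels to make them distinct.
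\end{proof}

Fix $f$ and such a cover. By Ehresmann's theorem, the spaces $M(f_b,t_\alpha)$ form a flat bundle $M_\alpha\to U_\alpha$, on which the Hermitian form is parallel. We next compare these bundles on overlaps.

Let $\alpha\le\gamma$ and $b\in U_\alpha\cap U_\gamma$. In the fiber $M=M_\gamma(b)$, let $W_\alpha$ be the image of $\widetilde H_k(A^{t_\alpha})$, and let $Y_\alpha:=W_\alpha^\perp$. By \eqref{eq:duality}, $Y_\alpha$ consists of the classes $[\partial c]$, where $c$ is a chain in $A^{-t_\alpha}$ with boundary in $A^{t_\gamma}$. Let $Y_\alpha^+$ and $Y_\alpha^-$ be the subspaces of $Y_\alpha$ obtained by requiring that $c$ also lie in $N_\alpha$ and in $\tau N_\alpha$, respectively. Set
\[
 I_\alpha:=Y_\alpha^++(Y_\alpha\cap W_\alpha).
\]
We write $W_\alpha^\gamma$, $Y_\alpha^\gamma$, $I_\alpha^\gamma$ when the ambient space matters. As $\alpha$ grows, $W_\alpha$ increases and $Y_\alpha$ decreases, and $W_\gamma=M$, $Y_\gamma=I_\gamma=0$.

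In the next two lemmas, $\sigma$ is a set of indices, $\gamma=\max\sigma$, and $b\in U_\sigma:=\bigcap_{\alpha\in\sigma}U_\alpha$. All indices are taken from $\sigma$. Call a vector of $M$ \emph{$\beta$-pure} if it lies in $Y_\alpha^+\cup Y_\alpha^-$ for every $\alpha\le\beta$.

\begin{lemma}\label{lem:pure}
The subspaces $Y_\alpha^\pm$ are isotropic, and $Y_\beta$ is spanned by $\beta$-pure vectors.
\end{lemma}

\begin{proof}
If two chains $c,c'$ lie in $N_\alpha$, then $\tau\partial c'$ is disjoint from $c$, and so it does not link $\partial c$. The same applies to $\tau N_\alpha$. This proves the first assertion.

In the fiber over $b$, put
\[
 X=A^{-t_\beta},\qquad X_0=A^{t_\gamma},\qquad
 N=\bigcap_{\alpha\le\beta}(N_\alpha\cup\tau N_\alpha),\qquad X_1=X_0\cup(X\cap N).
\]
Since $N$ is a union of arcs, the open set $X_1$ is forward invariant under the gradient flow, as are $X$ and $X_0$. A forward trajectory in $X$ either enters $X_0$ or accumulates at a critical point with value in $(-t_\beta,t_\gamma]$. Such a critical point lies in $N$, so in both cases the trajectory enters $X_1$. The flow therefore pushes each compact subset of $X$ into $X_1$. Together with excision, this shows that
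\[
 H_{k+1}(X\cap N,X_0\cap N)\cong H_{k+1}(X_1,X_0)\longrightarrow H_{k+1}(X,X_0)
\]
is onto. Thus each vector of $Y_\beta$ equals $[\partial c]$ for a relative cycle $c$ in $X\cap N$. Now $N$ is a disjoint union of open sets, each of which lies in $N_\alpha$ or in $\tau N_\alpha$ for every $\alpha\le\beta$. Splitting $c$ accordingly writes $[\partial c]$ as a sum of $\beta$-pure vectors.
\end{proof}

\begin{lemma}\label{lem:isotropic}
The subspaces $I_\alpha$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item They form a flat isotropic subbundle of $M_\gamma$ over $U_\alpha\cap U_\gamma$, and the inclusion $A^{t_\alpha}\subset A^{t_\gamma}$ induces a flat isometry $M_\alpha\cong I_\alpha^\perp/I_\alpha$.
\item For $\alpha\le\beta$, the image of $I_\alpha\cap I_\beta^\perp$ in $I_\beta^\perp/I_\beta\cong M_\beta$ is $I_\alpha^\beta$.
\item There is a basis of $M$ in which all $I_\alpha$ and $I_\alpha^\perp$ are coordinate subspaces. A basis vector in $I_\alpha^\perp\setminus I_\alpha$ lies in $I_\beta^\perp\setminus I_\beta$ for all $\beta\ge\alpha$.
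\end{enumerate}
\end{lemma}

\begin{proof}
(a) The form on $Y_\alpha/(Y_\alpha\cap W_\alpha)$ is nondegenerate. By Lemma~\ref{lem:pure}, the images of $Y_\alpha^+$ and $Y_\alpha^-$ in this quotient are isotropic and span it. They are therefore complementary subspaces of half the dimension. Hence $I_\alpha^\perp\cap Y_\alpha=I_\alpha$, so $I_\alpha$ is a maximal isotropic subspace of $Y_\alpha$. Taking orthogonal complements gives
\begin{equation}\label{eq:Iperp}
 I_\alpha^\perp=W_\alpha+I_\alpha,\qquad
 I_\alpha^\perp/I_\alpha\cong W_\alpha/(W_\alpha\cap Y_\alpha)\cong M_\alpha .
\end{equation}
In particular, $\dim I_\alpha$ is locally constant. The subbundles $W_\alpha$ and $Y_\alpha$ are flat. A chain that defines a vector of $Y_\alpha^+$ at $b$ still does so at all nearby points $b'$, because the conditions on it are open. Parallel transport thus maps $I_\alpha(b)$ into $I_\alpha(b')$, and hence onto it.

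(b) The image in question is isotropic and orthogonal to $W_\alpha^\beta$, so it is an isotropic subspace of $Y_\alpha^\beta$. By maximality, it suffices to show that it contains $I_\alpha^\beta$. The latter is spanned by two kinds of cycles: boundaries $\partial c\subset A^{t_\beta}$ with $c\subset A^{-t_\alpha}\cap N_\alpha$, and cycles in $A^{t_\alpha}$ that bound in $A^{-t_\alpha}$. In $M_\gamma$, both kinds define vectors of $I_\alpha\cap W_\beta\subset I_\alpha\cap I_\beta^\perp$.

(c) We first claim that $W_\alpha\cap Y_\beta$ is spanned by $\delta$-pure vectors, where $\delta=\min(\alpha,\beta)$. By Lemma~\ref{lem:pure}, a vector $v$ of this intersection is a sum $\sum_e v_e$. Here $e$ runs over the sign sequences $(e_j)_{j\le\delta}$, and $v_e\in Y_\beta\cap\bigcap_{j\le\delta}Y_j^{e_j}$. Let $w\in Y_\alpha$ be $\delta$-pure with sign sequence $e'$. By isotropy, $[v_e,w]=0$ unless $e=-e'$. Since $[v,w]=0$, this remaining term vanishes too. Such vectors $w$ span $Y_\alpha$, so each $v_e$ lies in $Y_\alpha^\perp=W_\alpha$. This proves the claim.

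Relabel $\sigma$ as $\{1,\dots,q\}$, and put $W_0=0$, $Y_0=M$. For $1\le\alpha\le q$ and $0\le\beta<q$, choose vectors of $W_\alpha\cap Y_\beta$ that form a basis modulo
\[
 (W_{\alpha-1}\cap Y_\beta)+(W_\alpha\cap Y_{\beta+1}).
\]
By the claim, we may take them $\min(\alpha,\beta)$-pure; for $\beta=0$ this is no condition. As for any two flags, these vectors together form a basis of $M$ in which all $W_j$ and $Y_j$ are coordinate subspaces. A vector chosen at $(\alpha,\beta)$ lies in $W_j$ exactly when $j\ge\alpha$, and in $Y_j$ exactly when $j\le\beta$. Hence every basis vector in $Y_j\setminus W_j$ lies in $Y_j^+$ or in $Y_j^-$.

The images of $Y_j^\pm$ in $Y_j/(Y_j\cap W_j)$ are complementary, so it follows that $I_j$ is a coordinate subspace. By \eqref{eq:Iperp}, so is $I_j^\perp$. The basis vectors in $I_j^\perp\setminus I_j$ are those in $W_j\setminus Y_j$, and these sets increase with $j$.
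\end{proof}

\subsection{Compatible polarizations}

By Lemma~\ref{lem:isotropic}, $M_\alpha$ is a subquotient of $M_\gamma$. We now turn these subquotients into direct summands in a consistent way.

A \emph{polarization} of a nondegenerate Hermitian space $M$ is a linear involution $J$ such that $[J\cdot,\cdot]$ is an inner product. The form is positive on the $1$-eigenspace $M^+$ and negative on the $(-1)$-eigenspace $M^-$. Given a polarization of $M=M_\gamma(b)$, define $\eta_\alpha$ to be
\[
 1\ \text{ on }I_\alpha,\qquad
 -1\ \text{ on }JI_\alpha,\qquad
 0\ \text{ on }(I_\alpha+JI_\alpha)^\perp .
\]
This operator is self-adjoint for the inner product and anticommutes with $J$. Moreover, $I_\alpha^\perp=I_\alpha\oplus\ker\eta_\alpha$.

\begin{definition}
For $b\in U_\sigma$, a \emph{$\sigma$-polarization} is a polarization of $M_{\max\sigma}(b)$ for which the operators $\eta_\alpha$, $\alpha\in\sigma$, commute.
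\end{definition}

\begin{lemma}\label{lem:contractible}
The $\sigma$-polarizations at $b$ form a nonempty contractible manifold. Each of them satisfies $\ker\eta_\alpha\subset\ker\eta_\beta$ for $\alpha\le\beta$ in $\sigma$.
\end{lemma}

\begin{proof}
Put $F_\alpha^1=I_\alpha$, $F_\alpha^0=I_\alpha^\perp$ and $F_\alpha^{-1}=M$. Order $\{-1,0,1\}^\sigma$ coordinatewise, and let $F^\nu=\bigcap_\alpha F_\alpha^{\nu_\alpha}$. A \emph{splitting} is a decomposition $M=\bigoplus_\nu G_\nu$ such that
\[
 F_\alpha^j=\bigoplus_{\nu_\alpha\ge j}G_\nu\qquad\text{for all }\alpha,j .
\]
Splittings exist by Lemma~\ref{lem:isotropic}(c). In any splitting, $G_\nu$ is a complement of $\sum_{\mu>\nu}F^\mu$ in $F^\nu$. Let $\mathfrak n$ be the nilpotent algebra of operators that map each $F^\nu$ into $\sum_{\mu>\nu}F^\mu$. Then the group $1+\mathfrak n$ acts simply transitively on the splittings.

Each splitting $G$ has a dual splitting $G^\vee_\nu=(\sum_{\mu\ne-\nu}G_\mu)^\perp$. Let $\dagger$ denote the adjoint for $[\cdot,\cdot]$. Then $\mathfrak n^\dagger=\mathfrak n$ and $(gG)^\vee=(g^\dagger)^{-1}G^\vee$. Write $G^\vee=gG$ with $g\in1+\mathfrak n$. Dualizing gives $g^\dagger=g$, and therefore $\exp(\frac12\log g)\,G$ is self-dual. The self-dual splittings thus form a single free orbit of the contractible group
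\[
 \{g\in1+\mathfrak n:\ g^\dagger g=1\}=\exp\{x\in\mathfrak n:\ x^\dagger=-x\}.
\]

By taking the joint eigenspaces of the $\eta_\alpha$, we identify a $\sigma$-polarization with a pair consisting of a self-dual splitting $G$ and a polarization $J$ with $JG_\nu=G_{-\nu}$. For fixed $G$, such a $J$ amounts to a polarization of $G_0$ and an inner product on one member of each pair $G_\nu,G_{-\nu}$, $\nu\ne0$. Inner products form a convex cone. Polarizations of $G_0$ form an open ball, since maximal positive subspaces are the graphs of strict contractions. This proves the first assertion.

The dimensions of the $G_\nu$ are the same for all splittings. By Lemma~\ref{lem:isotropic}(c), if $G_\nu\ne0$ and $\nu_\alpha=0$, then $\nu_\beta=0$ for all $\beta\ge\alpha$. This is the second assertion.
\end{proof}

Let $\varnothing\ne\sigma'\subset\sigma$ and $\beta=\max\sigma'$. A $\sigma$-polarization $J$ gives the identification
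\begin{equation}\label{eq:identify}
 M_\beta\cong I_\beta^\perp/I_\beta\cong\ker\eta_\beta\subset M_\gamma ,
\end{equation}
and $J$ preserves this subspace. By Lemma~\ref{lem:isotropic}(b), the operators $\eta_\alpha$ with $\alpha\in\sigma'$ restrict to the corresponding operators on $M_\beta$. So $J$ \emph{restricts} to a $\sigma'$-polarization. The map \eqref{eq:identify} sends the class of a cycle to the projection onto $\ker\eta_\beta$ of its class in $M_\gamma$. Since the kernels are nested, these identifications and restrictions are transitive.

Choose smooth functions $\eps_\alpha:B\to[0,1]$ such that
\[
 B_\alpha:=\supp(1-\eps_\alpha)\subset U_\alpha
 \qquad\text{and the sets}\qquad
 \Omega_\alpha:=\inte\{\eps_\alpha=0\}\quad\text{cover }B .
\]
Write $B_\sigma=\bigcap_{\alpha\in\sigma}B_\alpha$.

\begin{proposition}\label{prop:polarizations}
There are smooth polarizations $J_\gamma$ of the bundles $M_\gamma$, defined near $B_\gamma$, with the following property. Near each $B_\sigma$, the polarization $J_{\max\sigma}$ is a $\sigma$-polarization and restricts to $J_\beta$ for every $\beta\in\sigma$.
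\end{proposition}

\begin{proof}
The subbundles $I_\alpha$ are flat, so the $\sigma$-polarizations form a smooth fiber bundle over $U_\sigma$. We construct a germ $J_\sigma$ of a section along $B_\sigma$, compatible with all restrictions, by descending induction on $\#\sigma$. The germs already chosen for the sets $\sigma_1\supsetneq\sigma$ restrict to germs of $\sigma$-polarizations along the compact sets $B_{\sigma_1}$. By transitivity, two of them agree along $B_{\sigma_1}\cap B_{\sigma_2}=B_{\sigma_1\cup\sigma_2}$. They therefore define a germ along the union of these sets. This germ extends over $U_\sigma$, because the fibers are nonempty and contractible. Finally, take $J_\gamma=J_{\{\gamma\}}$.
\end{proof}

\section{The rank theorem}\label{sec:rank}

We keep the data chosen in Section~\ref{sec:linking}. For $\beta<\gamma$ we now have a $J$-invariant orthogonal decomposition
\begin{equation}\label{eq:overlap}
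 M_\gamma=M_\beta\oplus C,\qquad C=\im\eta_\beta,
 \qquad\text{over }\Omega_\beta\cap\Omega_\gamma ,
\end{equation}
and $\eta_\beta$ is an involution of $C$ that exchanges $C^+$ and $C^-$.

\subsection{A global Chern character form}

The flat connections need not preserve \eqref{eq:overlap}. We correct this by damping their off-diagonal parts.

\begin{lemma}\label{lem:connection}
There are connections $\nabla^\gamma$ on $M_\gamma|_{\Omega_\gamma}$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $J_\gamma$ is parallel, and the curvature $R$ satisfies $\tr R^j=0$ for all $j\ge1$.
\item Over $\Omega_\beta\cap\Omega_\gamma$, with $\beta<\gamma$, the operator $\eta_\beta$ is parallel and $\nabla^\gamma$ restricts to $\nabla^\beta$ on $M_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b\in\Omega_\gamma$ and let $\sigma=\{\alpha\le\gamma:\ b\in B_\alpha\}$. Near $b$, let $P_\nu$ be the projections onto the joint eigenspaces of the $\eta_\alpha$, $\alpha\in\sigma$. The flat connection $d$ of $M_\gamma$ preserves all $I_\alpha$ and $I_\alpha^\perp$, so $P_\mu\circ d\circ P_\nu=0$ unless $\mu\ge\nu$. With $J=J_\gamma$ and the convention $0^0=1$, define connections
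\begin{equation}\label{eq:D}
 D:=\sum_{\mu\ge\nu}\Bigl(\prod_{\alpha\in\sigma}\eps_\alpha^{\,\mu_\alpha-\nu_\alpha}\Bigr)P_\mu\circ d\circ P_\nu,
 \qquad
 \nabla^\gamma:=\tfrac12\,(D+J\circ D\circ J).
\end{equation}
Where $\eps_\alpha=1$, removing $\alpha$ from $\sigma$ does not change $D$. Hence these local definitions agree, and they define $\nabla^\gamma$ on all of $\Omega_\gamma$. By construction it commutes with $J$.

To compute the curvature near $b$, replace $\eps_\alpha$ by $\eps_\alpha+\delta$ in \eqref{eq:D}, where $\delta>0$. Call the resulting connections $D_\delta$ and $\nabla_\delta$. With $g=\prod_{\alpha\in\sigma}(\eps_\alpha+\delta)^{\eta_\alpha}$, the flat connection $D'=g\circ d\circ g^{-1}$ satisfies
\[
 D'=D_\delta-\sum_{\alpha\in\sigma}\eta_\alpha\,d\log(\eps_\alpha+\delta).
\]
The last sum anticommutes with $J$. Therefore $D'=\nabla_\delta+\theta$, where the one-form $\theta$ anticommutes with $J$. The part of the equation $(D')^2=0$ that commutes with $J$ reads $R_\delta=-\theta\wedge\theta$. An even power of a matrix of one-forms has trace zero, so $\tr R_\delta^j=0$. Letting $\delta\to0$ proves (a).

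On $\Omega_\beta$ we have $\eps_\beta=0$, so only the terms with $\mu_\beta=\nu_\beta$ occur in \eqref{eq:D}. Thus $D$ commutes with $\eta_\beta$, and so does $\nabla^\gamma$. The eigenspaces contained in $\ker\eta_\beta$ have $\nu_\alpha=0$ for all $\alpha\ge\beta$. Moreover, the compression of $d$ to $\ker\eta_\beta$ is the flat connection of $I_\beta^\perp/I_\beta\cong M_\beta$. Hence the restriction of \eqref{eq:D} to $\ker\eta_\beta$ is the formula defining $\nabla^\beta$. This proves (b).
\end{proof}

Let $\ch(M_\gamma^\pm)$ be the Chern character forms of these connections. In \eqref{eq:overlap}, $\eta_\beta$ is a parallel isomorphism from $C^+$ to $C^-$. Consequently
\[
 \omega:=\ch(M_\gamma^+)-\ch(M_\gamma^-)\qquad\text{on }\Omega_\gamma
\]
defines a closed form on all of $B$. Write $\omega_j$ for its component of degree $2j$. By Lemma~\ref{lem:connection}(a),
\begin{equation}\label{eq:omega}
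 \omega_j=2\ch_j(M_\gamma^+)\qquad\text{on }\Omega_\gamma,\quad j\ge1 .
\end{equation}

\subsection{The K-theory class}

We now realize a multiple of $\omega$ in complex K-theory. It matters for the sequel that this multiple is prime to $3$.

\begin{proposition}\label{prop:class}
There is a class $\xi\in\KK(B)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The Chern character of $\xi$ is represented by $2^m\omega$.
\item Let $B'\subset B$ be a compact submanifold such that no $f_b$ with $b\in B'$ has a critical value in $(-T,T)$. Let $M\to B'$ be the flat bundle with fibers $\widetilde H_k(A^0(f_b))$. Then $\xi|_{B'}=2^m([M^+]-[M^-])$ for any polarization of $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Construction.}
Choose anticommuting self-adjoint involutions $c_1,\dots,c_m$ of $\C^{2^m}$. Over $\Omega_\gamma$, set
\[
 \cE_\gamma=M_\gamma\otimes\C^{2^m},\qquad
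 \Phi_\gamma=\sum_{\alpha\le\gamma}(1-\eps_\alpha)\,\eta_\alpha\otimes c_\alpha ,
\]
where each summand is extended by zero outside $B_\alpha$. The operator $\Phi_\gamma$ is smooth and self-adjoint, and it exchanges the subbundles $\cE_\gamma^\pm=M_\gamma^\pm\otimes\C^{2^m}$. The operators $(1-\eps_\alpha)\eta_\alpha$ commute, so
\[
 \Phi_\gamma^2=\sum_{\alpha\le\gamma}(1-\eps_\alpha)^2\eta_\alpha^2\otimes1 .
\]
Let $\Psi_\gamma=\psi(\Phi_\gamma)$, where $\psi$ is a smooth odd real function equal to $1$ on $[1,\infty)$.

Over $\Omega_\beta\cap\Omega_\gamma$, with $\beta<\gamma$, write $\cE_\gamma=\cE_\beta\oplus\mathcal C$, where $\mathcal C=C\otimes\C^{2^m}$. The operator $\Phi_\gamma$ commutes with $\eta_\beta\otimes1$. It restricts to $\Phi_\beta$ on $\cE_\beta$, and $\Phi_\gamma^2\ge1$ on $\mathcal C$. Hence
\begin{equation}\label{eq:Psi}
 \Psi_\gamma=\Psi_\beta\oplus\Psi_{\mathcal C},\qquad \Psi_{\mathcal C}^2=1 .
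\end{equation}
In particular, at each point of $B$ the image of $1-\Psi_\gamma^2$ is independent of $\gamma$.

Choose smooth sections $s_1,\dots,s_e$, where $s_j$ is a section of some $\cE^-_{\beta(j)}$ with compact support in $\Omega_{\beta(j)}$. We require that, at each point of $B$, the sections belonging to some one bundle $\cE_\beta^-$ span its fiber. By \eqref{eq:Psi}, each $(1-\Psi_{\beta(j)}^2)s_j$ defines a smooth section of every $\cE_\gamma^-$. These sections give compatible bundle maps $Q:\C^e\to\cE_\gamma^-$ with image $(1-\Psi_\gamma^2)\cE_\gamma^-$. The identity $y=\Psi_\gamma^2y+(1-\Psi_\gamma^2)y$ shows that
\begin{equation}\label{eq:surjection}
 \cE_\gamma^+\oplus\C^e\longrightarrow\cE_\gamma^-,\qquad (x,v)\longmapsto\Psi_\gamma x+Qv,
\end{equation}
is onto. By \eqref{eq:Psi}, its kernel is independent of $\gamma$. The kernels therefore form a vector bundle $\mathcal X$ on $B$, and we put $\xi=[\mathcal X]-e$.

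\medskip\noindent
\textbf{Proof of (a).}
For an isomorphism $S:X\to X'$ of bundles with connections, let $\cs(S)$ be the Chern--Simons form of the line segment joining the two connections on $X$. Thus $d\cs(S)=\ch(X)-\ch(X')$. This form is additive under direct sums and is unchanged by composition with parallel isomorphisms. It also satisfies $\cs(S^{-1})=-\cs(S)$.

Give $\mathcal X$ any connection, and give $\cE_\gamma^\pm$ the connections induced by $\nabla^\gamma$. The map \eqref{eq:surjection} and the orthogonal projection onto its kernel define an isomorphism
\[
 S_\gamma:\cE_\gamma^+\oplus\C^e\longrightarrow\cE_\gamma^-\oplus\mathcal X .
\]
On an overlap we have $S_\gamma=S_\beta\oplus S$, where $S:\mathcal C^+\to\mathcal C^-$ is the restriction of $\Psi_{\mathcal C}$. The parallel involution $\eta=\eta_\beta\otimes1$ of $\mathcal C$ commutes with $\Psi_{\mathcal C}$, so $S^{-1}=\eta S\eta$. It follows that $\cs(S)=\cs(S^{-1})=-\cs(S)$, and so $\cs(S)=0$. The forms $\cs(S_\gamma)$ thus define a global form on $B$. Its differential is $2^m\omega+e-\ch(\mathcal X)$, which proves (a).

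\medskip\noindent
\textbf{Proof of (b).}
Over $B'$, the inclusions $A^{t_\alpha}\subset A^0$ are homotopy equivalences, and the form on $M$ is nondegenerate by \eqref{eq:duality}. Hence $M_\alpha=M$ and $\eta_\alpha=0$ for all $\alpha$, and the $J_\gamma$ define a polarization of $M$. Now $\Psi_\gamma=0$, the map $Q$ is onto, and $\mathcal X=\cE^+\oplus\ker Q$. This gives $\xi|_{B'}=[\cE^+]-[\cE^-]$. Any two polarizations of $M$ are homotopic, so the choice of polarization does not matter.
\end{proof}

\subsection{The cubic model and the proof of the rank theorem}

Identify $\R^n$ with $\C^l$ and consider the odd function
\[
 q(z):=\operatorname{Re}\,(z_1^3+\dots+z_l^3),\qquad z\in\Sph^{n-1}.
\]
By Euler's identity, $0$ is a regular value of $q$. The function is invariant under multiplication by the group $G$ of cube roots of unity. Let $\chi$ denote the standard character of $G$.

\begin{lemma}\label{lem:cubic}
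The space $M=\widetilde H_k(A^0(q))$ has a $G$-invariant polarization for which
\[
 [M^+]-[M^-]=\pm(\chi-\chi^{-1})^l
\]
in the representation ring of $G$.
\end{lemma}

\begin{proof}
We use the retraction of Pham \cite{Pham}. Put $w_j=z_j^3$, and move $w_j$ along a line segment to $\max(\operatorname{Re}w_j,0)$. This does not decrease $\operatorname{Re}w_j$, and it lifts continuously and equivariantly to $z_j$. After radial normalization, it deformation retracts $A^0(q)$ onto the join
\[
 G*\dots*G\subset\Sph^1*\dots*\Sph^1=\Sph^{n-1}.
\]
Hence $M=\widetilde H_0(G)^{\otimes l}=(\chi\oplus\chi^{-1})^{\otimes l}$.

A linking number in the sphere is, up to a fixed sign, the intersection number of the corresponding cones. The cone over a join is a product of cones. The form on $M$ is therefore, up to a global sign, the $l$th tensor power of the form for $l=1$. For $l=1$ it is $i$ times a nondegenerate real skew form, so it has signature $(1,1)$. The two eigenlines of $G$ are orthogonal, and hence they have opposite signs. The formula follows.
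\end{proof}

We can now prove the topological result behind Theorem~\ref{intro:cuts}.

\begin{theorem}\label{thm:rank}
Let $n\ge2$ be even, and let $(f_p)_{p\in\R^n}$ be an asymptotically linear family of admissible functions on $\Sph^{n-1}$. Then the open set $\{p:\ r(f_p)\ge n\}$ is nonempty.
\end{theorem}

\begin{proof}
Suppose that $r(f_p)<n$ for all $p$.

\medskip\noindent
\textbf{Step 1: a family over $\CP^l$.}
For large $|p|$ and $0\le\theta\le1$, consider $(1-\theta)\ip p\cdot+\theta f_p$. This function can vanish only in a narrow band around the equator $p^\perp$. In that band it has positive derivative along the meridians directed towards $p/|p|$. So it is admissible and has a contractible positive set. After a cutoff, we may therefore assume that $f_p=\ip p\cdot$ for large $|p|$.

Let $\lambda$ be the hyperplane bundle on $\CP^l$, and let $E=\lambda^{\oplus l}$. The homogeneous coordinates give a section $s=(z_1,\dots,z_l)$ of $E$ that vanishes only at $[1:0:\dots:0]$. Identify $\{z_0\ne0\}$ with $\C^l=\R^n$, and trivialize $\lambda$ there by $z_0/|z_0|$. Then $s(p)=p/\sqrt{1+|p|^2}$. Hence $f_p/\sqrt{1+|p|^2}$ extends to an admissible family over $\CP^l$. Near $\CP^{l-1}=\{z_0=0\}$, this family consists of the nonzero linear functions $\ip s\cdot$.

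\medskip\noindent
\textbf{Step 2: extension to a disc bundle.}
Let $B$ be the closed unit disc bundle of $\lambda^3$, with $\CP^l$ as its zero section. Pull back $\lambda$ and $E$ to $B$. Over $\partial B$, the tautological unit section of $\lambda^3$ reduces the structure group of $\lambda$ to $G$. Thus $q$ defines a smooth family over $\partial B$, which we extend to a collar by pullback. A partition of unity joins it to the family of Step~1. The result is a family $f^1$ over $B$ that is admissible on an open neighborhood $\mathcal U$ of $\CP^l\cup\partial B$.

Smooth admissible families are dense. To see this, let $h$ be a smooth function on $S(E)$ and consider its odd part. The configurations $\pm u_1,\dots,\pm u_j$ of $2j$ distinct points in one fiber form a manifold of dimension $\dim B+j(n-1)$. The vanishing of the odd part and of its fiberwise gradient at these points imposes $jn$ independent conditions on the $1$-jets of $h$. Take $j=\dim B+1$ and apply the multijet transversality theorem \cite[Chapter~II, Theorem~4.13]{GG} over a slightly larger open disc bundle. For generic $h$ no such configuration exists, and so the set $Z$ of the odd part is finite in every fiber.

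Choose a smooth admissible family $f^2$ close to $f^1$. Let $\varphi:B\to[0,1]$ be a cutoff supported in $\mathcal U$ and equal to $1$ near $\CP^l\cup\partial B$. Since admissibility is open, the family
\[
 f^0=\varphi f^1+(1-\varphi)f^2
\]
is admissible on all of $B$. Apply Lemma~\ref{lem:charts}, with $T$ so small that $q$ has no critical value in $(-T,T)$. Choose the smooth approximation $f$ so that $|f-f^0|<T/2$ everywhere and $f=f^0$ over $\partial B$. Let $\omega$ and $\xi$ be the form and the class constructed from $f$.

\medskip\noindent
\textbf{Step 3: the class $\xi$ vanishes.}
Since $t_\gamma>T/2$, we have $A^{t_\gamma}(f_b)\subset A^0(f^0_b)$, and hence
\[
 \dim M_\gamma(b)\le r(f_b^0).
\]
Thus the bundles $M_\gamma$ have rank less than $2l$ over $\CP^l$ and rank zero over $\CP^{l-1}$. In particular, $\omega$ vanishes on $\CP^{l-1}$. The constant $\omega_0=\operatorname{rank}M_\gamma^+-\operatorname{rank}M_\gamma^-$ is therefore zero, so that
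\[
 \operatorname{rank}M_\gamma^+<l\qquad\text{over }\CP^l .
\]

Restrict all forms to $\CP^l$. For $1\le j<l$, the form $\omega_j$ is exact, because $H^{2j}(\CP^l)\to H^{2j}(\CP^{l-1})$ is injective. The $l$th Chern form of each $M_\gamma^+$ vanishes identically. By Newton's identities, $\ch_l(M_\gamma^+)$ is then a polynomial without constant term in $\ch_1(M_\gamma^+),\dots,\ch_{l-1}(M_\gamma^+)$, and this polynomial depends only on $l$. By \eqref{eq:omega}, $\omega_l$ is globally such a polynomial in $\omega_1,\dots,\omega_{l-1}$. So $\omega_l$ is exact as well.

Proposition~\ref{prop:class}(a) now gives $\ch(\xi|_{\CP^l})=0$. The ring
\[
 \KK(B)\cong\KK(\CP^l)=\Z[\lambda]/(\lambda-1)^{l+1}
\]
is torsion-free \cite{Ati67}. Therefore $\xi=0$.

\medskip\noindent
\textbf{Step 4: the class $\xi$ is nonzero on $\partial B$.}
By Proposition~\ref{prop:class}(b) and Lemma~\ref{lem:cubic},
\[
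 \xi|_{\partial B}=\pm2^m(\lambda-\lambda^{-1})^l\big|_{\partial B}.
\]
By the Thom isomorphism \cite{Ati67} and the exact sequence of $(B,\partial B)$, the kernel of $\KK(B)\to\KK(\partial B)$ is the ideal generated by $\lambda^3-1$. Step~3 implies that $2^m(\lambda-\lambda^{-1})^l$ belongs to this ideal. Substituting $\zeta=e^{2\pi i/3}$ for $\lambda$, we find that
\[
 (\zeta-1)^{l+1}\quad\text{divides}\quad 2^m(\zeta-\zeta^{-1})^l\qquad\text{in }\Z[\zeta].
\]
Both $\zeta-1$ and $\zeta-\zeta^{-1}$ have norm $3$. Hence $3^{l+1}$ divides $4^m3^l$, a contradiction.
\end{proof}

\section{Proof of Gr\"unbaum's conjecture}\label{sec:cuts}

It remains to obtain a counterpart of Theorem~\ref{thm:rank} in odd dimensions, and to apply both statements to the functions $V_p$.

\subsection{A suspension for odd dimensions}

\begin{proposition}\label{prop:odd}
Let $n=2k+1\ge3$ and $a>0$. Let $(f_p)_{p\in\R^n}$ be a family of admissible functions on $\Sph^{n-1}$ such that $f_p=\ip p\cdot$ for large $|p|$. Then
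\[
 \dim H_k\bigl(A^{-t}(f_p),A^t(f_p)\bigr)\ge n+1
\]
for all $(p,t)$ in a nonempty open subset of $\R^n\times(0,a)$.
\end{proposition}

\begin{proof}
Choose $R>0$ such that $f_p=\ip p\cdot$ for $|p|\ge R$. Let $\varphi:\R^n\to[0,1]$ be continuous, compactly supported, and equal to $1$ for $|p|\le R$. Write points of $\Sph^n$ as $(v,y)\in\R^n\times\R$, and put $u=v/|v|$ away from the poles. For $(p,s)\in\R^{n+1}$, define
\[
 g_{p,s}(v,y):=\varphi(p)\,|v|^2\bigl(f_p(u)-ay\bigr)+\bigl(1-\varphi(p)\bigr)\ip pv+sy .
\]
This is an asymptotically linear family of odd $C^1$ functions on $\Sph^n$. On the equator $y=0$, the function $g_{p,s}$ equals $f_p$. For $|p|\le R$ and $|y|<1$,
\[
 g_{p,s}=(1-y^2)\bigl(f_p(u)-h_s(y)\bigr),
\]
where
\[
 h_s(y)=ay-\frac{sy}{1-y^2},\qquad h_s'(y)=a-s\,\frac{1+y^2}{(1-y^2)^2}.
\]

We check admissibility. If $Z(g_{p,s})$ misses the equator, then the sign of $y$ divides it as required. If it meets the equator, then $Z(f_p)\ne\varnothing$, so $|p|<R$, and $h_s'(0)=0$, so $s=a$. In that case $h_s'$ vanishes only at $0$, and $g_{p,s}$ is nonzero at the poles. Hence $Z(g_{p,s})=Z(f_p)\times\{0\}$, and $g_{p,s}$ is admissible because $f_p$ is.

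By Theorem~\ref{thm:rank}, the set $A=\{g_{p,s}>0\}$ satisfies
\begin{equation}\label{eq:suspended}
 \widetilde b_k(A)\ge n+1
\end{equation}
for all $(p,s)$ in a nonempty open set. We may assume that $s\ne0$ on this set.

Suppose that $|p|\ge R$. For fixed $y$, the function $g_{p,s}$ increases with $\ip pu$. Since $k+1<n$, a $k$-cycle in $A$ can be moved off the closed semicircle $u=-p/|p|$. It can then be slid within $A$, keeping $y$ fixed, into the open semicircle $u=p/|p|$. As $k\ge1$, it bounds in $A$, contrary to \eqref{eq:suspended}. Thus $|p|<R$. If $s<0$ or $s\ge a$, then $h_s$ is monotone and $A$ contracts along meridians to a pole. Hence $0<s<a$.

Now $h_s$ increases on an interval $[-y_0,y_0]$, with $0<y_0<1$, and decreases on both sides of it. Put $t=h_s(y_0)\in(0,a)$. This is a continuous, strictly decreasing function of $s$. In the coordinates $(u,y)$, the open sets
\[
 X_1=A\cap\{y<y_0\},\qquad
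 X_2=\bigl(A\cap\{y>y_0\}\bigr)\cup\bigl(A^t(f_p)\times(-y_0,1)\bigr)
\]
cover $A$, and $X_1\cap X_2=A^t(f_p)\times(-y_0,y_0)$. Increasing $y$ contracts $X_2$ to the north pole. Moving $y$ to $-y_0$ deformation retracts $X_1$ onto $A^{-t}(f_p)\times\{-y_0\}$. By excision,
\[
 \widetilde H_k(A)\cong H_k(X_1,X_1\cap X_2)\cong H_k\bigl(A^{-t}(f_p),A^t(f_p)\bigr).
\]
The proposition follows from \eqref{eq:suspended}.
\end{proof}

\subsection{Counting barycentric hyperplanes}

\begin{theorem}\label{thm:cuts}
Let $K\subset\R^n$, $n\ge2$, be a convex body. Suppose that at each interior point only finitely many halving hyperplanes are barycentric. Then
\[
 \#\mathcal B_K(p)\ge2\lceil n/2\rceil+1
\]
for almost every $p$ in some nonempty open subset of $\inte K$.
\end{theorem}

\begin{proof}
Let $\Theta:\R\to\R$ be smooth, odd and nondecreasing, equal to the identity on $[-\frac14,\frac14]$, and constant on $[\frac13,\infty)$. Choose a ball $\{|p|\le R\}$ containing $K$. Let $\varphi:\R^n\to[0,1]$ be continuous, compactly supported, and equal to $1$ on this ball. By Lemma~\ref{lem:gradient},
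\[
 f_p:=\varphi(p)\,\Theta\circ V_p+\bigl(1-\varphi(p)\bigr)\ip p\cdot
\]
is a family of odd functions, continuous in the $C^1$ norm and linear for large $|p|$. For $p\in\inte K$ and $|t|<\frac14$ we have $A^t(f_p)=A^t(V_p)$.

Suppose that $p\notin\inte K$. Choose $e\ne0$ with $\ip{p-x}e\ge0$ for all $x\in K$, taking $e=p$ when $|p|>R$. Then \eqref{eq:gradient} gives $\ip{\nabla f_p}e\ge0$, so $f_p$ is nondecreasing along the meridians directed towards $e/|e|$. Each set $A^t(f_p)$ is therefore empty, contractible, or the whole sphere. In particular,
\begin{equation}\label{eq:outside}
 \widetilde H_i\bigl(A^t(f_p)\bigr)=0\qquad\text{for }p\notin\inte K,\quad0\le i\le n-2 .
\end{equation}

Every $f_p$ is admissible. Indeed, if $\varphi(p)<1$, then $\ip{\nabla f_p}p>0$ except at $\pm p/|p|$. At these two points $f_p\ne0$, and so $Z(f_p)=\varnothing$. If $\varphi(p)=1$, then $Z(f_p)$ consists of the unit normals of the halving hyperplanes that are barycentric at $p$. This set is finite by assumption.

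\medskip\noindent
\textbf{Even dimensions.}
By Theorem~\ref{thm:rank}, $r(f_p)\ge n$ on a nonempty open set. By \eqref{eq:outside}, this set lies in $\inte K$. Let $p$ be a point of it at which Lemma~\ref{lem:morse} holds. For a small regular value $t>0$ we have $\widetilde b_{n/2-1}(A^t)\ge n$, so the total Betti number of $A^t$ is at least $n+1$. Apply Lemma~\ref{lem:morse} to the levels $t$ and $1$, noting that $A^1(V_p)=\varnothing$. It gives at least $n+1$ critical points of $V_p$ with positive value. No two of them are antipodal, so they determine $n+1$ distinct barycentric hyperplanes.

\medskip\noindent
\textbf{Odd dimensions.}
Let $n=2k+1$, and apply Proposition~\ref{prop:odd} with $a=\frac14$. We obtain a nonempty open set of points $p$ and an open interval of levels $t\in(0,\frac14)$ for which
\begin{equation}\label{eq:relative}
 \dim H_k(A^{-t},A^t)\ge2k+2 .
\end{equation}
Since $1\le k\le n-2$, these points lie in $\inte K$ by \eqref{eq:outside}. Take such a $p$ at which Lemma~\ref{lem:morse} holds, and take $t$ to be a regular value of $V_p$. By \eqref{eq:relative}, $V_p$ has at least $2k+2$ critical points with $|V_p|<t$. They give at least $k+1$ barycentric hyperplanes.

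The set $A^t$ is nonempty, since otherwise $A^{-t}=\Sph^{n-1}$ and \eqref{eq:relative} would fail. Alexander duality in $\Sph^{2k}$ gives $\widetilde b_k(A^{-t})=\widetilde b_{k-1}(A^t)$. The exact sequence of the pair then yields
\[
 2k+2\le\widetilde b_k(A^{-t})+\widetilde b_{k-1}(A^t)=2\,\widetilde b_{k-1}(A^t).
\]
Hence the total Betti number of $A^t$ is at least $k+2$, and $V_p$ has at least $k+2$ critical points with $V_p>t$. These determine $k+2$ further hyperplanes. Altogether, $\#\mathcal B_K(p)\ge2k+3=n+2$.
\end{proof}

If the hypothesis of Theorem~\ref{thm:cuts} fails, then $\mathcal B_K(p)$ is infinite for some $p\in\inte K$. This completes the proof of Theorem~\ref{intro:cuts} and Corollary~\ref{intro:conj}.

\begin{remark}
Lemma~\ref{lem:gradient} holds, with the same proof, when volumes and centroids are taken with respect to a positive Lipschitz density on $K$. The remaining arguments are unchanged, so Theorem~\ref{intro:cuts} also holds for such weighted centroids.
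\end{remark}

\begin{remark}
The bound is sharp in the plane, since no interior point of a triangle is the midpoint of more than three chords. We do not know whether $2\lceil n/2\rceil+1$ is optimal for $n\ge3$.
\end{remark}

\begin{thebibliography}{WXY26}

\bibitem[Ati67]{Ati67}
M.~F. Atiyah, \emph{K-Theory}, Benjamin, New York, 1967.

\bibitem[Ati69]{Ati69}
M.~F. Atiyah, The signature of fibre-bundles, in \emph{Global Analysis (Papers in Honor of K.~Kodaira)}, Univ. Tokyo Press, 1969, 73--84.

\bibitem[BK16]{BK16}
P.~V.~M. Blagojevi\'c and R.~Karasev, Local multiplicity of continuous maps between manifolds, arXiv:1603.06723.

\bibitem[BL73]{BL73}
W.~Browder and G.~R. Livesay, Fixed point free involutions on homotopy spheres, \emph{T\^ohoku Math. J.} 25 (1973), 69--87.

\bibitem[BL95]{BL95}
J.-M. Bismut and J.~Lott, Flat vector bundles, direct images and higher real analytic torsion, \emph{J. Amer. Math. Soc.} 8 (1995), 291--363.

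\bibitem[CFG91]{CFG}
H.~T. Croft, K.~J. Falconer and R.~K. Guy, \emph{Unsolved Problems in Geometry}, Springer, New York, 1991.

\bibitem[CL83]{CL}
R.~Charney and R.~Lee, Cohomology of the Satake compactification, \emph{Topology} 22 (1983), 389--423.

\bibitem[EG92]{EG}
L.~C. Evans and R.~F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, Boca Raton, 1992.

\bibitem[GG73]{GG}
M.~Golubitsky and V.~Guillemin, \emph{Stable Mappings and Their Singularities}, Springer, New York, 1973.

\bibitem[Gom10]{Gomi}
K.~Gomi, Twisted K-theory and finite-dimensional approximation, \emph{Comm. Math. Phys.} 294 (2010), 863--889.

\bibitem[GP02]{GP}
M.~Goresky and W.~Pardon, Chern classes of automorphic vector bundles, \emph{Invent. Math.} 147 (2002), 561--612.

\bibitem[Gr\"u61]{Gru61}
B.~Gr\"unbaum, On some properties of convex sets, \emph{Colloq. Math.} 8 (1961), 39--42.

\bibitem[Gr\"u63]{Gru63}
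B.~Gr\"unbaum, Measures of symmetry for convex sets, in \emph{Convexity}, Proc. Sympos. Pure Math. 7, Amer. Math. Soc., 1963, 233--270.

\bibitem[JZ26]{JZ}
X.~Jiao and H.~Zhu, Barycentric cuts at maximal depth and a five-cut theorem, arXiv:2608.01721.

\bibitem[Kar11]{Kar11}
R.~N. Karasev, Geometric coincidence results from multiplicity of continuous maps, arXiv:1106.6176.

\bibitem[Mil63]{Milnor}
J.~Milnor, \emph{Morse Theory}, Ann. of Math. Stud. 51, Princeton Univ. Press, 1963.

\bibitem[MTY25]{MTY}
S.~Myroshnychenko, K.~Tatarko and V.~Yaskin, Answers to questions of Gr\"unbaum and Loewner, \emph{Adv. Math.} (2025), arXiv:2404.15188.

\bibitem[Pha65]{Pham}
F.~Pham, Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales, \emph{Bull. Soc. Math. France} 93 (1965), 333--367.

\bibitem[PTW22]{PTW}
Z.~Pat\'akov\'a, M.~Tancer and U.~Wagner, Barycentric cuts through a convex body, \emph{Discrete Comput. Geom.} 68 (2022), 1133--1154; arXiv:2003.13536.

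\bibitem[WXY26]{WXY}
S.~Wang, G.~Xiong and K.~Yang, A complete solution to the Gr\"unbaum--Loewner centroid problems, arXiv:2606.19865.

\end{thebibliography}

\end{document}
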